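\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\tp}{{}^{\mathrm t}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Thomae formula for cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The fourth powers of Jacobi's three theta constants are proportional to
the differences of the roots of the cubic defining an elliptic curve.
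This suffices to invert the period map, but the classical theory gives
more. It expresses the factor of proportionality by a period, and the
derivative of the odd theta function by a period and the discriminant.
Thomae \cite{T} found exact formulas of this kind for hyperelliptic
curves. Bershadsky and Radul \cite{BR} and Nakayashiki \cite{N} treated
$2N$-th powers of theta constants of cyclic coverings of $\PP^1$ of degree
$N$, and Matsumoto and Terasoma \cite{MT2} computed the constant for triple
coverings by degeneration. For plane quartics, a formula of Klein gives the
product of the even theta constants (see \cite{LRZ}).

Allcock, Carlson and Toledo \cite{ACT} uniformized the moduli space of
cubic surfaces by the periods of cyclic cubic threefolds, the triple
coverings of $\PP^3$ branched along these surfaces. Matsumoto and Terasoma
attached $80$ theta constants $\Theta_v$ to such a threefold. Their main
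theorem \cite[Theorem 5.7]{MT} inverts the period map by the equality
\begin{equation}\label{eq:MT}
(\Theta_v^3)_v=(Z_v)_v\quad\text{in }\PP^{79},
\end{equation}
where the $Z_v$ are Coble's invariants of six points in $\PP^2$. Allcock and
Freitag \cite{AF} constructed the same projective model from Borcherds
products; see also van Geemen \cite{vG}. The equality \eqref{eq:MT}
determines only ratios. It concerns only $80$ characteristics, and only
four of the ten moduli of cubic threefolds. For an arbitrary smooth cubic
threefold $Y=\{F=0\}$, the closest result that we know is the theorem of
Mumford and Beauville \cite{B}: one odd theta function $\theta_\delta$ of the
intermediate Jacobian $J(Y)$ begins with $\kappa F$, for some
$\kappa\neq0$.

In this paper we remove the three restrictions. For every smooth cubic
threefold and every rational characteristic, we compute the leading Taylor
term of the theta function up to a root of unity, with no undetermined
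constant (Theorem \ref{main}). Let $\Omega$ be the matrix of $B$-periods and
$\Delta$ the discriminant, normalized as in \S\ref{ss:J} and \S\ref{ss:disc}.
Then
\begin{equation}\label{eq:kappa}
\kappa^8=\det(\Omega/2\pi\ii)^4\,\Delta(F).
\end{equation}
An $N$-torsion point $\ep$ outside the theta divisor is a sum of three lines
of $Y$, with Pl\"ucker vectors $p_1,p_2,p_3$. On the surface of lines there
is a section $\Phi$ of $\mathcal O(N)$ whose divisor is $N$ times the sum
of their incidence curves. Let $\vartheta_\ep$ be
$\theta_{\delta+\ep}$ multiplied by the root of unity in
\eqref{eq:vartheta}. If the three lines are of the first type, our formula is
\[
\vartheta_\ep(0)^{2N}=\kappa^{2N}\prod_{i=1}^3
\frac{\Phi(p_i)}{\Phi(q_i)}\left(\frac{[\varpi,p_i]}{h(p_i)}\right)^N .
\]
Here $q_1,q_2,q_3$ are the sides of an auxiliary triangle on $Y$, $\varpi$ is
its plane, and $[\varpi,p_i]$ and $h(p_i)$ are explicit determinants.
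Theorem \ref{main} also covers lines of the second type and points on the
theta divisor.

For a cyclic cubic threefold the formula becomes
\[
\Theta_v^3=\pm\frac{\kappa^3}{\prod_{i<j}(a_i-a_j)^2(a_i+a_j)}\,Z_v,
\]
where $a_1,\dots,a_5$ are the parameters in the normal form of \cite{MT}
and the sign is independent of $v$ (Corollary \ref{cor:MT}). This implies
\eqref{eq:MT}, which is not used in the proof. We also obtain an analogue of
Klein's formula for the $528$ even theta constants of any smooth cubic
threefold:
\begin{equation}\label{eq:klein}
\prod_{m\in\{0,\frac12\}^{10}\text{ even}}\theta_m(\tau,0)
=2^{528}\det(\Omega/2\pi\ii)^{264}\,\Delta(F)^{33}.
\end{equation}

Our main tool is a prime form on the surface of lines, named after the prime
form of a curve \cite{F}. Clemens and Griffiths \cite[\S13]{CG} showed that
the tangent hyperplane of the theta divisor at the difference of two skew
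lines is their span. Thus the gradient of $\theta_\delta$ is proportional to
the exterior product of two Pl\"ucker vectors, and the prime form is the
factor of proportionality. The value of $\theta_\delta$ at a sum of three
lines is expressed by a product of three prime forms.

The paper is arranged as follows. Section 2 fixes the periods and computes
the differential of the Abel--Jacobi map. Section 3 studies the prime form.
Section 4 proves \eqref{eq:kappa} and \eqref{eq:klein}. As in \cite{LRZ}, we
first prove them up to constants and then evaluate on one family. Our family
degenerates to the Segre cubic, a degeneration studied by Gwena \cite{Gw}.
Section 5 contains the main theorem and its application to cubic surfaces.

We note one limitation. For a general $Y$ we determine the $2N$-th power of
a theta constant, as in \cite{N}. We pass to the $N$-th power only for cyclic
cubic threefolds and the characteristics in \eqref{eq:MT}.

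\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item $V=\C^5$ consists of row vectors and has the standard basis
$e_1,\dots,e_5$. We put $x\cdot y=\sum x_iy_i$, $\one=(1,\dots,1)$ and
$\tr x=x\cdot\one$.
\item For multivectors of total degree $5$, the number $[\xi,\eta,\dots]$ is
the coefficient of $e_1\wedge\dots\wedge e_5$ in $\xi\wedge\eta\wedge\cdots$.
\item A line is regarded as a two dimensional subspace $\ell\subset V$. A
Pl\"ucker vector of $\ell$ is a generator of $\bigwedge^2\ell$. Sections of
$\mathcal O(k)$ are homogeneous functions of degree $k$ of the Pl\"ucker
vector.
\item $dF_x$ is the differential of $F$ at $x$.
\item $\ii=\sqrt{-1}$ and $\ee(x)=\exp(2\pi\ii x)$.
\end{itemize}

\section{Lines on a cubic threefold and its periods}

\subsection{The intermediate Jacobian}\label{ss:J}
Let $F$ be a cubic form on $V$ such that $Y=\{F=0\}\subset\PP^4$ is smooth.
Let $\nu$ be the contraction of $\mathrm{vol}=dx_1\wedge\dots\wedge dx_5$
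with the Euler vector field. For $\gamma\in H_3(Y,\Z)$ put
\[
u(\gamma)=\frac1{(2\pi\ii)^2}\int_{T(\gamma)}\frac{x\,\nu}{F^2}\in V,
\]
where $T(\gamma)\subset\PP^4-Y$ is the tube over $\gamma$. The residues of the
forms $x_i\nu/F^2$ are a basis of $H^{2,1}(Y)$ \cite{Gr}. Hence the vectors
$u(\gamma)$ form a lattice $L$, and $J(Y)=V/L$. For a symplectic basis
$A_1,\dots,A_5,B_1,\dots,B_5$, let $\Omega$ and $\tau\Omega$ be the matrices
with rows $u(B_i)$ and $u(A_i)$. The sign of the symplectic form is chosen
so that $\tau$ lies in the Siegel upper half space $\mathfrak H_5$.

Let $S$ be the Fano surface of lines on $Y$. We translate the Abel--Jacobi
map $\alpha:S\to J(Y)$ so that $\alpha(\ell_1)+\alpha(\ell_2)+\alpha(\ell_3)=0$
whenever $\ell_1+\ell_2+\ell_3$ is a plane section of $Y$. This is possible
because all plane sections are rationally equivalent. We use the following
known results.

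\begin{theorem}\label{known}
\begin{enumerate}
\item {\rm(\cite{CG}, \cite{B})} The surface $S$ is smooth and connected.
The map $\alpha$ is an embedding and induces $\mathrm{Alb}(S)\simeq J(Y)$.
\item {\rm(\cite[\S13]{CG}, \cite{B})} The set $\Theta=\alpha(S)-\alpha(S)$
is a theta divisor. Its only singular point is $0$, which has multiplicity
three and tangent cone $F=0$.
\item {\rm(\cite[\S10, \S11]{CG})} For general $\ell\in S$, the lines other
than $\ell$ which meet $\ell$ form a smooth irreducible projective curve. If
$C$ is its numerical class, then $\mathcal O_S(1)\equiv3C$ and
$\alpha^*\mathcal O(\Theta)\equiv2C$.
\item {\rm(\cite[\S2.2]{CM})} An indecomposable principally polarized
abelian fivefold whose theta divisor has a triple point is a hyperelliptic
Jacobian or the intermediate Jacobian of a smooth cubic threefold.
\end{enumerate}
\end{theorem}

The incidence divisor $I\subset S\times S$ is the reduced closure of the set
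of pairs of distinct lines which meet. A general hyperplane section through
a given line is a smooth cubic surface, so no line meets all the others.
Therefore the fibers of both projections $I\to S$ are curves, and every
component of $I$ dominates both factors. We write $C_\ell$ for the
restriction of the divisor $I$ to $S\times\{\ell\}$.

\subsection{The differential of the Abel--Jacobi map}
Let $p$ be a Pl\"ucker vector of $\ell\in S$. After a change of coordinates
in $SL(V)$ we have $p=e_1\wedge e_2$. For $x\in\ell$ write
\[
Q(x)=(\partial_3F,\partial_4F,\partial_5F)(x)
=x_1^2Q_0+x_1x_2Q_1+x_2^2Q_2,\qquad h(p)=\det(Q_0,Q_1,Q_2).
\]
The line is said to be of the first type if $h(p)\ne0$, and of the second
type otherwise. For $w\in\ell$, define $\varphi_w\in\mathrm{Hom}(\ell,V/\ell)$
by the vector product
\[
\varphi_w(x)=\frac{Q(w)\times Q(x)}{w_1x_2-w_2x_1}.
\]
This is bilinear in $w$ and $x$. Without coordinates, it is characterized by
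\begin{equation}\label{eq:phi}
[w,x,\varphi_w(x),y,y']=dF_w(y)\,dF_x(y')-dF_w(y')\,dF_x(y)
\qquad(y,y'\in V).
\end{equation}
Since $dF_x(\varphi_w(x))=0$, we have $\varphi_w\in T_\ell S$. We need the
tangent bundle theorem of \cite{CG} with its exact normalization.

\begin{lemma}\label{lem:tangent}
We have $d\alpha(\varphi_w)=\pm w$, with a universal sign.
\end{lemma}
\begin{proof}
The vector field $\xi=\overline{\nabla F}/|\nabla F|^2$ of type $(1,0)$
satisfies $dF_x(\xi(x))=1$ and $\xi(tx)=t^{-2}\xi(x)$. Let $\lambda$ be a
linear form on $V$. From $dF\wedge\nu=3F\,\mathrm{vol}$ we get
\[
\frac{\lambda\nu}{F^2}+d\Bigl(\frac{\lambda\,\iota_\xi\nu}{F}\Bigr)
=\frac{3\lambda\,\iota_\xi\mathrm{vol}+d(\lambda\,\iota_\xi\nu)}{F}.
\]
This is a closed form on $\PP^4-Y$ with a simple pole. Its Leray residue is
the contraction of the numerator with $\xi$. The residue is closed and of
type $(3,0)+(2,1)$, so it can be used to compute $\alpha$. Its $(2,1)$-part
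is $\lambda\,\iota_\xi\bar\partial\iota_\xi\nu$. Hence
\[
\lambda(d\alpha(\varphi_w))=\pm\frac1{2\pi\ii}\int_{\PP(\ell)}
\lambda(x)\,[x,dx,\varphi_w(x),\xi,\bar\partial\xi].
\]
We may take $w=e_1$ and $x=e_1+te_2$. By \eqref{eq:phi}, $dF_x(\xi)=1$ and
$dF_x(\bar\partial\xi)=0$, the integrand is
$-t^{-1}dt\wedge\bar\partial\psi$, where $\psi(t)=\lambda(x)\,dF_w(\xi(x))$.
We have $\psi(0)=\lambda(w)$ and $\psi(t)=O(|t|^{-1})$ at infinity. Stokes'
theorem gives the lemma.
\end{proof}

We orient the tubes so that $d\alpha(\varphi_w)=w$. In particular
$w\mapsto\varphi_w$ is an isomorphism $\ell\to T_\ell S$. The next
definition lets us treat both types of lines together.

\begin{definition}\label{def:arc}
An arc at $p$ is a holomorphic germ $p(t)$ of Pl\"ucker vectors of lines on
$Y$, with $p(0)=p$ and with nonzero velocity $\varphi_w\in T_\ell S$. We
choose $y\in V$ with $dF_w(y)\neq0$ and attach to the arc the function
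\[
h_p(t)=\frac{[p(t),p,y]}{t^2\,dF_w(y)}.
\]
\end{definition}

We have $h_p(0)=h(p)$. Indeed, we may take $w=e_1$, and then
\[
\varphi_w(e_1)\times\varphi_w(e_2)=(Q_0\times Q_1)\times(Q_0\times Q_2)
=h(p)\,Q(w).
\]

\subsection{Theta functions}
For $m=(m',m'')\in\Q^{10}$ put
\[
\theta_m(\tau,z)=\sum_{k\in\Z^5+m'}
\ee\bigl(\tfrac12k\tau\cdot k+k\cdot(z+m'')\bigr).
\]
By Theorem \ref{known}(2), there are a unique odd
$\delta\in\{0,\frac12\}^{10}$ and a number $\kappa\ne0$ such that
\begin{equation}\label{eq:sigma}
\sigma(u):=\kappa^{-1}\theta_\delta(\tau,u\Omega^{-1})=F(u)+O(|u|^5).
\end{equation}
The divisor of $\sigma$ is the inverse image of $\Theta$. For $\ep\in\Q^{10}$
put $u_\ep=(\ep'\tau+\ep'')\Omega$ and
$\chi_\ep(u)=\ee(\ep'\cdot u\Omega^{-1})$. For $n\in\Z^{10}$ we have
\begin{equation}\label{eq:j}
\sigma(u+u_n)=j_n(u)\sigma(u),\qquad j_n(u)=j_n(0)\chi_n(u)^{-1}.
\end{equation}
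We define
\begin{equation}\label{eq:vartheta}
\vartheta_\ep(u)=\ee\bigl(-\ep'\cdot(\delta''+\tfrac12\ep'')\bigr)\,
\theta_{\delta+\ep}(\tau,u\Omega^{-1})
=\kappa\,\chi_\ep(u+\tfrac12u_\ep)\,\sigma(u+u_\ep).
\end{equation}

\begin{lemma}\label{lem:intrinsic}
The number $\vartheta_\ep(0)/\kappa$ depends only on $F$ and the vector
$u_\ep$.
\end{lemma}
\begin{proof}
By the transformation formula \cite{I1}, a change of symplectic basis
multiplies $\sigma$ by $\exp\beta(u,u)$ for a symmetric bilinear form
$\beta$. It adds $-2\beta(u_\ep,\cdot)$ to the linear form $\log\chi_\ep$.
This follows from \eqref{eq:j} for $u_\ep\in L$, and by $\Q$-linearity in
general. The two changes cancel in $\chi_\ep(\frac12u_\ep)\sigma(u_\ep)$.
\end{proof}

\section{Theta functions restricted to the Fano surface}

\subsection{The prime form}
Let $\tilde S\subset V$ be the inverse image of $\alpha(S)$. It is a connected
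complex surface. A point $a\in\tilde S$ determines a line $\ell_a$, and
$T_a\tilde S=\ell_a$ by Lemma \ref{lem:tangent}. We always consider $a$
together with a Pl\"ucker vector $p_a$ of $\ell_a$.

\begin{proposition}\label{prop:prime}
There is a unique holomorphic section $P$ of
$\mathcal O(1)\boxtimes\mathcal O(1)$ on $\tilde S\times\tilde S$ such that
\begin{equation}\label{eq:prime}
[p_a,p_b,y]=P(a,b)\,d\sigma_{a-b}(y)\qquad(y\in V).
\end{equation}
It has the following properties.
\begin{enumerate}
\item $P(a,b)=P(b,a)$ and $P(a+u_n,b)=j_n(a-b)^{-1}P(a,b)$.
\item The divisor of $P$ is the inverse image of $I$.
\item If $a(t)$ is the lift of an arc at $p_a$ with $a(0)=a$, then
$P(a(t),a)=h_{p_a}(t)(1+O(t))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\sigma(a-b)=0$ identically, $d\sigma_{a-b}$ vanishes on
$\ell_a+\ell_b$. If $\ell_a\ne\ell_b$, then $a-b\notin L$, so
$d\sigma_{a-b}\ne0$. The form $[p_a,p_b,\cdot\,]$ has kernel $\ell_a+\ell_b$
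for skew lines and is zero otherwise. Thus \eqref{eq:prime} defines a
holomorphic $P$ outside the locus $\ell_a=\ell_b$. This locus has codimension
two, so $P$ extends.

(1) follows from \eqref{eq:j} and the evenness of $d\sigma$.

(2) The zero set of $P$ has pure codimension one and agrees with $I$ off the
diagonal, hence everywhere. By (1), the divisor of $P(\cdot,b)$ on $S$ has
class $3C-2C=C$. For general $b$ its support is an irreducible curve of class
$C$, so it is reduced. Every component of $I$ dominates $S$, and (2) follows.

(3) We have $a(t)-a=tw+O(t^2)$ by Lemma \ref{lem:tangent}. Hence
$d\sigma_{a(t)-a}(y)=t^2dF_w(y)+O(t^3)$ by \eqref{eq:sigma}.
\end{proof}

\subsection{Triangles and sums of three lines}

\begin{definition}\label{def:triangle}
A triangle is a triple $w_1,w_2,w_3\in V$ such that
$F(\lambda_1w_1+\lambda_2w_2+\lambda_3w_3)=\lambda_1\lambda_2\lambda_3$. Its
plane and its sides are
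\[
\varpi=w_1\wedge w_2\wedge w_3,\qquad q_1=w_2\wedge w_3,\quad
q_2=w_3\wedge w_1,\quad q_3=w_1\wedge w_2.
\]
\end{definition}

Any plane section consisting of three nonconcurrent lines gives a triangle.
Fix one. Choose $m_1,m_2,m_3\in\tilde S$ over its sides, with $p_{m_j}=q_j$
and $m_1+m_2+m_3=0$. Put
\begin{equation}\label{eq:g}
g(x)=\frac{P(x,m_1)P(x,m_2)P(x,m_3)}{[\varpi,p_x]}\qquad(x\in\tilde S).
\end{equation}

\begin{lemma}
The section $g$ of $\mathcal O(2)$ is holomorphic and has no zeros. It
satisfies $g(x+u_n)=j_n(x)^{-3}g(x)$.
\end{lemma}
\begin{proof}
The functional equation follows from $\sum m_j=0$. We must show that the
divisor of $[\varpi,\cdot\,]$ on $S$ is $\sum_jC_{\ell_{m_j}}$. A line on $Y$
meets the plane if and only if it meets a side, so these divisors have the
same support. Both have class $3C$. Suppose that each side is general in the
sense of Theorem \ref{known}(3). Then the three curves are reduced and
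irreducible. They are distinct, since the $j$-th curve contains exactly the
two sides other than the $j$-th. The equality follows in this case.

Near the given triangle, the triples of sides are parametrized by an open
subset of $I$, through any two of the sides. The fibers of $I\to S$ are
curves, so the triangles with three general sides are dense. The equality of
divisors passes to the limit.
\end{proof}

\begin{proposition}\label{prop:add}
There is a constant $c$ with $c^2=g(m_1)g(m_2)g(m_3)$ such that
\begin{equation}\label{eq:add}
\sigma(a_1+a_2+a_3)=c\,\frac{P(a_1,a_2)P(a_1,a_3)P(a_2,a_3)}
{g(a_1)g(a_2)g(a_3)}\qquad(a_i\in\tilde S).
\end{equation}
Moreover $\alpha(S)+\alpha(S)+\alpha(S)=J(Y)$.
\end{proposition}
\begin{proof}
The fraction has degree $0$ in each Pl\"ucker vector. It has the same factors
of automorphy as the left hand side, because
\[
j_n(a_1+a_2+a_3)\,j_n(a_1-a_2)\,j_n(a_1-a_3)=j_n(a_1)^3.
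\]
Its divisor is the sum of the three inverse images of $I$. This sum is
reduced, as every component of $I$ dominates both factors. If two distinct
lines $\ell_1,\ell_2$ meet and $\ell$ is the residual line in their plane,
then $\sum\alpha(\ell_i)=\alpha(\ell_3)-\alpha(\ell)\in\Theta$. So the left
hand side vanishes on this divisor. Its quotient by the fraction is a
holomorphic function on $S^3$, hence a constant $c$.

To find $c$, let $\lambda_1,\lambda_2,\lambda_3$ be the coordinates on the
plane as in Definition \ref{def:triangle}. Take $a_j=m_j+ty_j+O(t^2)$ with
$y_j\in\ell_{m_j}=\{\lambda_j=0\}$. Then
$P(a_i,a_j)=tL_{ij}(y_i,y_j)+O(t^2)$ for linear forms $L_{ij}$. The
coefficient of $t^3$ in \eqref{eq:add} gives
\[
\lambda_1(y_2+y_3)\lambda_2(y_1+y_3)\lambda_3(y_1+y_2)\prod_jg(m_j)
=c\,L_{12}L_{13}L_{23}.
\]
Thus $c\ne0$. By unique factorization, $L_{ij}=c_k\lambda_k(y_i+y_j)$ for
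$\{i,j,k\}=\{1,2,3\}$, and $\prod g(m_j)=c\,c_1c_2c_3$.

Since $\varpi=q_3\wedge w_3$, the equalities \eqref{eq:prime} and
\eqref{eq:g} give
\[
g(x)\,d\sigma_{x-m_3}(w_3)=P(x,m_1)P(x,m_2).
\]
Put $x=m_3+ty+O(t^2)$ and compare the coefficients of $t^2$. As
$dF_y(w_3)=\lambda_1(y)\lambda_2(y)$, we get $g(m_3)=c_1c_2$. Likewise
$g(m_1)=c_2c_3$ and $g(m_2)=c_1c_3$. Hence $c=c_1c_2c_3$ and
$c^2=\prod g(m_j)$.

Finally, $\alpha(S)+\alpha(S)+\alpha(S)$ is closed and irreducible. It
contains $\Theta$, since every line lies in a plane section made of three
lines. It is not contained in $\Theta$, since $c\ne0$. So it is $J(Y)$.
\end{proof}

\section{The cubic term of the theta function}

\subsection{Comparison with the discriminant}\label{ss:disc}
The discriminant of cubic forms on $V$ is an irreducible polynomial $\Delta$
of degree $80$. We normalize it by
\[
\Delta(F)=-3^{-11}\,\mathrm{Res}(\partial_1F,\dots,\partial_5F),
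\qquad\Delta(x_1^3+\dots+x_5^3)=-3^{69}.
\]

\begin{proposition}\label{prop:const}
The equalities \eqref{eq:kappa} and \eqref{eq:klein} hold for every smooth
cubic form $F$ and every symplectic basis.
\end{proposition}

The proof occupies this section. Let $\Xi(\tau)$ be the left hand side of
\eqref{eq:klein}.

\begin{lemma}\label{lem:rigid}
Both equalities hold up to constant factors independent of $F$ and of the
basis.
\end{lemma}
\begin{proof}
By the transformation formula, $\kappa^8/\det\Omega^4$ does not depend on the
basis. Neither does $\Xi/\det\Omega^{264}$, since $\Xi$ is a modular form of
weight $264$ for $Sp(10,\Z)$ \cite{I2}. Thus both are holomorphic functions
on $U=\{\Delta\neq0\}$. They have no zeros, because $\kappa\ne0$ and $\Theta$
has no singular point of even multiplicity. When $F$ is multiplied by $t$,
the matrix $\Omega$ is multiplied by $t^{-2}$ and $\kappa$ by $t^5$. So the
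two functions are homogeneous of degrees $80$ and $33\cdot80$. Divide them by
$\Delta$ and $\Delta^{33}$ respectively, and let $\phi$ be either of the
resulting functions on $\PP(U)$.

Restrict $\phi$ to a Lefschetz pencil, and let $t$ be a parameter at a
singular member. Choose the basis so that the vanishing cycle is a multiple
of $B_1$. Then $\Omega$ is single valued, hence meromorphic at $t=0$ by the
regularity of periods. By the nilpotent orbit theorem, $\mathrm{Im}\,\tau$ is
bounded below by a positive definite matrix (see \cite{S} for both theorems).
So the theta functions and their third derivatives are bounded at $z=0$. By
\eqref{eq:sigma}, $\phi$ is meromorphic at $t=0$.

The group $H_1(\PP(U),\Z)\simeq\Z/80\Z$ is finite, so $\phi$ has winding
number $0$ along every loop. Thus $\phi$ has neither zeros nor poles on the
pencil, and is constant on it. Two general points lie on a Lefschetz pencil,
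so $\phi$ is constant.
\end{proof}

\subsection{A family degenerating to the Segre cubic}
Let $\mathcal N$ be the set of the ten permutations of $(1,1,1,-1,-1)$. Put
\[
\mathcal Q(n)=\sum_{\eta\in\mathcal N}(n\cdot\eta)^2=12\,n\cdot n-2(\tr n)^2,
\qquad e_0=-\one .
\]
Then $(\Z^5,\mathcal Q/12)$ is the dual of the root lattice $A_5$. Its nonzero
vectors with $\mathcal Q(n)<34$ are the following, where $i,j,k$ are distinct
elements of $\{0,\dots,5\}$.
\begin{equation}\label{eq:short}
\begin{array}{c|cccc}
n&\pm e_i&\pm(e_i+e_j)&e_i+e_j+e_k&e_i-e_j\\ \hline
\mathcal Q(n)&10&16&18&24
\end{array}
\end{equation}
Let $M=\{n\in\Z^5\mid\tr n\text{ is even}\}$, and let $K$ be a matrix whose
rows are a basis of $M$. Thus $\det K=\pm2$. For $t\ne0$ small and $r$ near
$-1$, put
\[
\tau=\frac1{8\pi\ii}K\Bigl(\log t\sum_{\eta\in\mathcal N}\tp\eta\,\eta
+\log r\;\tp\one\,\one\Bigr)\tp K\in\mathfrak H_5,\qquad
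z=\frac1{2\pi\ii}\,x\,\tp K .
\]
Let $\delta\equiv(e_1K^{-1},\frac14\one\,\tp K)$ modulo $\Z^{10}$. Writing
$n=kK$ in the theta series, we get
\begin{equation}\label{eq:W}
\theta_\delta(\tau,z)=\pm2\ii\,t^{5/4}r^{1/8}\,W(x),\qquad
W(x)=\sum_{\tr n>0\text{ odd}}c_n\sinh(n\cdot x),
\end{equation}
where $n\in\Z^5$ and
$c_n=(-1)^{(\tr n-1)/2}\,t^{(\mathcal Q(n)-10)/8}\,r^{((\tr n)^2-1)/8}$.
The exponents are nonnegative integers. By \eqref{eq:short},
\[
W=\sum_{i=1}^5\sinh x_i+r^3\sinh(\tr x)
-t\,r\sum_{1\le i<j<k\le5}\sinh(x_i+x_j+x_k)+O(t^3).
\]
By symmetry, the linear term of $W$ is $(1+r^3+O(t))\tr x$. The implicit
function theorem gives a holomorphic function $r(t)$ with $r(0)=-1$ for which
this term vanishes. From now on $r=r(t)$, and $F_t$ is the cubic term of $W$.

With $x_0=-\tr x$ we have $F_0=\frac16\sum_{i=0}^5x_i^3$. This is the Segre
cubic, whose singular points are the ten nodes $\eta\in\mathcal N$. For a
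given $\eta$, the terms of $W$ displayed above have $n\cdot\eta=\pm1$, except
for one term of the last sum, which has $n\cdot\eta=3$. Since the linear term
vanishes,
\begin{equation}\label{eq:value}
F_t(\eta)=\tfrac16\sum c_n\bigl((n\cdot\eta)^3-n\cdot\eta\bigr)=4t+O(t^2).
\end{equation}
Below, $\sim$ means that the ratio tends to $1$ as $t\to0$.

\begin{lemma}\label{lem:disc}
We have $\Delta(F_t)\sim-2^{-32}t^{10}$.
\end{lemma}
\begin{proof}
For $F$ near $F_0$, let $d_\eta(F)$ be the critical value of $F$ near $\eta$
on the affine hyperplane $\tr x=1$. Then
$d_\eta(F)=F(\eta)+O(|F-F_0|^2)$. The ten smooth hypersurfaces $d_\eta=0$ are
distinct, and they are the branches of $\Delta=0$. Hence
$\Delta=E\prod d_\eta$ for a unit $E$. We compute $E(F_0)$ from the identity
\[
\Delta\Bigl(\frac16\sum_{i=0}^5b_i^{-2}x_i^3\Bigr)
=-3^{69}\,6^{-80}\prod_{i=0}^5b_i^{-32}\prod_\pm(b_0\pm b_1\pm\dots\pm b_5).
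\]
To prove it, note that both sides are polynomials of degree $80$ in the
$b_i^{-2}$, and that the right hand side is irreducible. Where a linear factor
vanishes, the cubic is singular at $x_i=\pm b_i$. So the two sides are
proportional, and they agree for $b_0\to\infty$.

At $b=(1,\dots,1)$, the product of the $22$ nonzero linear factors is
$6\cdot4^5\cdot2^{10}\cdot(-2)^5\cdot(-4)=3\cdot2^{28}$. The other ten are
$b_0-\sum\eta_ib_i$, which equal $3F(\eta)$ to first order. Therefore
$E(F_0)=-2^{-52}$, and \eqref{eq:value} gives the lemma.
\end{proof}

In particular $Y_t=\{F_t=0\}$ is smooth for small $t\neq0$.

\begin{lemma}\label{lem:mu}
For a suitable symplectic basis, $Y_t$ has the normalized period matrix
$\tau$, and $\Omega=2\pi\ii\,\mu\,\tp K^{-1}$ for a scalar $\mu$. We have
$\mu^2\to4$ as $t\to0$.
\end{lemma}
\begin{proof}
The theta divisor of $\tau$ has a triple point whose projective tangent cone
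$Y_t$ is smooth. For a product of abelian varieties, the equation of the cone
would be a product of forms in disjoint sets of variables. For a Jacobian, it
would be a $3\times3$ determinant of linear forms \cite[Ch.~VI]{ACGH}. Both
kinds of cubics are singular. By Theorem \ref{known}(4), $\tau$ belongs to a
smooth cubic threefold, which Theorem \ref{known}(2) identifies with $Y_t$.
A linear change of coordinates, or a rescaling of the equation, transforms the
period vectors by the same linear map up to a scalar. So we may assume
$u=\mu x$. This is the first assertion.

Trivialize $H_3(Y_t,\Z)$ over the universal covering of the punctured disc.
The first assertion is an analytic condition on $\log t$ for each of the
countably many bases. So one basis works everywhere, and $\mu$ is a
holomorphic function of $\log t$. One turn around $t=0$ adds to $\tau$ the
positive definite integral matrix
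\[
\mathsf N=\tfrac14K\Bigl(\sum\tp\eta\,\eta\Bigr)\tp K .
\]
It preserves the lattices $L$ and $\Z^5\tau+\Z^5$, so it multiplies $\mu$ by a
root of unity. Hence, for some $d>0$, the monodromy of $d$ turns fixes the
column $B=(B_i)$ and sends $A=(A_i)$ to $A+d\,\mathsf NB$.

By \eqref{eq:value} and the Picard--Lefschetz formula, this monodromy is
$\gamma\mapsto\gamma\pm d\sum(\gamma\cdot\gamma_\eta)\gamma_\eta$, where the
$\gamma_\eta$ are the ten disjoint vanishing cycles. Their rational span is
isotropic and contains the $B_i$. Thus $\gamma_\eta=k_\eta B$ with
$k_\eta\in\Z^5$, and $\sum\tp k_\eta k_\eta=\mathsf N$, the sign being fixed by
positivity. It follows that
\begin{equation}\label{eq:PL}
\sum\tp u(\gamma_\eta)\,u(\gamma_\eta)=\tp\Omega\,\mathsf N\,\Omega
=(\pi\ii\mu)^2\sum\tp\eta\,\eta .
\end{equation}

It remains to show that $u(\gamma_\eta)\to\pm2\pi\ii\,\eta$. By symmetry, take
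$\eta=(1,1,1,-1,-1)$ and the chart $x_5=-1$. The Hessian matrix of $F_0$ at
$\eta$ is $\mathrm{diag}(1,1,1,-1)-\tp\one\,\one$, of size four and determinant
$1$. So there are Morse coordinates $y$ with $F_t=v-\frac12\sum y_i^2$, where
$v=O(t)$, and with
$x\nu=\pm(\eta+O(|t|+|y|))\,dy$, where $dy=dy_1\wedge\dots\wedge dy_4$. The
ball $\sum y_i^2\le2v$ has volume $2\pi^2v^2$. Hence
\[
\int_{T(\gamma_\eta)}\frac{dy}{F_t^2}
=\pm2\pi\ii\,\frac{d^2}{dv^2}(2\pi^2v^2)=\pm(2\pi\ii)^3,
\]
and the remaining terms contribute $o(1)$. Now \eqref{eq:PL} gives
$\mu^2\to4$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:const}}
By Lemma \ref{lem:rigid}, it suffices to compare leading terms on the family
$F_t$. Lemma \ref{lem:mu} gives $\det(\Omega/2\pi\ii)^2\to2^8$. With
Lemma \ref{lem:disc} we get
\begin{equation}\label{eq:lead}
\det(\Omega/2\pi\ii)^4\Delta(F_t)\sim-2^{-16}t^{10},\qquad
\det(\Omega/2\pi\ii)^{264}\Delta(F_t)^{33}\sim-t^{330}.
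\end{equation}
By \eqref{eq:W}, $\kappa=\pm2\ii\,t^{5/4}r^{1/8}\mu^{-3}$. So
$\kappa^8\sim-2^{-16}t^{10}$, which proves \eqref{eq:kappa}.

An even theta constant $\theta_m$ is a sum of terms
$\pm t^{\mathcal Q(n)/8}r^{(\tr n)^2/8}$, where $n$ runs over the coset
$m'K+M$ of $M$ in $\frac12M$. If $m'=0$, it tends to $1$. For each $m'\ne0$
there are sixteen values of $m''$, and their sum lies in $4\Z^5$. Hence, for a
fixed $n$, the product of the sixteen signs is $1$. In computing $\Xi$ we may
therefore give the sign $+$ to one chosen term in each coset.

By \eqref{eq:short}, $M$ has minimum $16$ and contains $15$ pairs $\pm n$
with $\mathcal Q(n)=16$ and $15$ pairs with $\mathcal Q(n)=24$. Take such an
$n$, and let $n'\equiv n$ modulo $2M$ with $n'\ne\pm n$. Then
\[
2\mathcal Q(n)+2\mathcal Q(n')=\mathcal Q(n+n')+\mathcal Q(n-n')\ge128,
\]
so $\mathcal Q(n')\ge40$. Thus the $\pm n/2$ are the only shortest vectors of
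thirty distinct nonzero cosets. Each coset contributes the leading term
$2^{16}t^{\mathcal Q(n)/2}r^{(\tr n)^2/2}$ to $\Xi$, and the exponent of $r$ is
even. Together they contribute $2^{480}t^{300}$.

The remaining coset is $e_1+M$. If we give the sign $+$ to the term $e_1$, its
sixteen even theta constants are
\[
2t^{5/4}r^{1/8}\,y_1\sum c_n\sin\bigl(\tfrac\pi2\,n\cdot y\bigr),
\]
where $y\in\{\pm1\}^5$ has at most two entries $-1$. For the six vectors with
at most one such entry, the sum tends to $4$. For $y\in\mathcal N$, we subtract
$\sum c_n\,n\cdot y=0$ as in \eqref{eq:value} and find that the sum is
$-4t+O(t^2)$. The product of the sixteen $y_1$ is $-1$. So this coset
contributes $-2^{48}t^{30}$, and $\Xi\sim-2^{528}t^{330}$. With
\eqref{eq:lead}, this proves \eqref{eq:klein}. \qed

\section{The Thomae formula and the 80 polynomials}

\subsection{The main theorem}
We collect the notation used in the statement.
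\begin{itemize}
\item $\Omega$, $\alpha$, $\Theta$, $C_\ell$: the $B$-periods, the Abel--Jacobi
map, the theta divisor and the incidence curves. See \S\ref{ss:J}.
\item $\vartheta_\ep$: the theta function with characteristic $\delta+\ep$,
normalized in \eqref{eq:vartheta}. We write $d\vartheta_\ep$ for its
differential at $u=0$, and $\bar u_\ep$ for the image of $u_\ep$ in $J(Y)$.
\item $p_i$, $p_i(t)$, $h_i(t)$: a Pl\"ucker vector of a line $\ell_i$, an arc
at $p_i$, and its function $h_{p_i}(t)$. See Definition \ref{def:arc}. The arc
is arbitrary, provided that it lies in none of the curves $C_{\ell_j}$ under
consideration.
\item $\varpi$, $q_i$: the plane and the sides of a triangle. See
Definition \ref{def:triangle}. The triangle is arbitrary, provided that its
plane misses the $\ell_i$. A general triangle does so.
\end{itemize}

\begin{theorem}[Main Theorem]\label{main}
Let $Y=\{F=0\}$ be any smooth cubic threefold, with any symplectic basis of
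$H_3(Y,\Z)$. Let $N\geq1$ and $\ep\in\frac1N\Z^{10}$.
\begin{enumerate}
\item If $\bar u_\ep=0$, then $\vartheta_\ep(u)=\pm\kappa F(u)+O(|u|^5)$, where
\[
\kappa^8=\det(\Omega/2\pi\ii)^4\,\Delta(F).
\]
\item If $\bar u_\ep\notin\Theta$, then
$\bar u_\ep=\alpha(\ell_1)+\alpha(\ell_2)+\alpha(\ell_3)$ for some lines
$\ell_i$. For any such lines, $N(C_{\ell_1}+C_{\ell_2}+C_{\ell_3})$ is the
divisor of a section $\Phi$ of $\mathcal O_S(N)$, and
\[
\vartheta_\ep(0)^{2N}=\kappa^{2N}\prod_{i=1}^3
\left(\frac{[\varpi,p_i]^N}{\Phi(q_i)}\,
\lim_{t\to0}\frac{\Phi(p_i(t))}{h_i(t)^N}\right).
\]
\item If $\bar u_\ep\in\Theta-\{0\}$, then
$\bar u_\ep=\alpha(\ell_1)-\alpha(\ell_2)$ for some lines $\ell_i$. For any
such lines, $N(C_{\ell_1}-C_{\ell_2})$ is the divisor of a rational function
$\Psi$ on $S$, and for all $y\in V$,
\[
d\vartheta_\ep(y)^{2N}=\kappa^{2N}\lim_{t\to0}
\frac{\Psi(p_1(t))}{\Psi(p_2(t))}
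\left(\frac{[p_1(t),p_2,y]\,[p_1,p_2(t),y]}{h_1(t)\,h_2(t)}\right)^N .
\]
\end{enumerate}
In each case this is the first nonzero Taylor term of $\vartheta_\ep$. If the
lines are of the first type, and skew in case {\rm(3)}, the limits are
obtained by putting $t=0$ and $h_i(0)=h(p_i)$.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}
The order of vanishing is given by Theorem \ref{known}(2). For integral $\ep$
we have $\vartheta_\ep=\pm\vartheta_0$, so (1) follows from
Proposition \ref{prop:const}.

(2) The lines exist by Proposition \ref{prop:add}. Lift them to
$a_i\in\tilde S$ with $a_1+a_2+a_3=u_\ep$, and put
\[
G(x)=\chi_\ep(x)\,\frac{P(x,a_1)P(x,a_2)P(x,a_3)}{g(x)}.
\]
This is a section of $\mathcal O(1)$ on $\tilde S$, whose divisor is the
inverse image of $\sum C_{\ell_i}$. By \eqref{eq:j}, for $n\in\Z^{10}$,
\begin{equation}\label{eq:mult}
G(x+u_n)=\frac{\chi_\ep(u_n)}{\chi_n(u_\ep)}\,G(x)
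=\ee(\ep'\cdot n''-\ep''\cdot n')\,G(x).
\end{equation}
So $G^N$ descends to $S$. The asserted formula does not change when $\Phi$ is
rescaled, so we may take $\Phi=G^N$. By \eqref{eq:g},
$\sum m_j=0$ and $c^2=\prod g(m_j)$,
\[
\prod_jG(m_j)=c^{-2}\prod_i[\varpi,p_i]\,g(a_i).
\]
By Proposition \ref{prop:prime}(3),
\[
\prod_i\lim_{t\to0}\frac{G(a_i(t))}{h_i(t)}
=\chi_\ep(u_\ep)\,\frac{\prod_{i<j}P(a_i,a_j)^2}{\prod_ig(a_i)}.
\]
Divide the second equality by the first, and use \eqref{eq:add} and
\eqref{eq:vartheta}. We get
\[
\prod_i\left(\frac{[\varpi,p_i]}{G(m_i)}\lim_{t\to0}
\frac{G(a_i(t))}{h_i(t)}\right)
=\chi_\ep(u_\ep)\,\sigma(u_\ep)^2=\frac{\vartheta_\ep(0)^2}{\kappa^2}.
\]
The $N$-th power of this equality is (2).

(3) Lift the lines so that $a_1-a_2=u_\ep$, and put
$G(x)=\chi_\ep(x)P(x,a_1)/P(x,a_2)$. This function also satisfies
\eqref{eq:mult}, so we may take $\Psi=G^N$. By \eqref{eq:prime},
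\begin{multline*}
\frac{G(a_1(t))}{G(a_2(t))}\cdot
\frac{[p_1(t),p_2,y]\,[p_1,p_2(t),y]}{h_1(t)h_2(t)}\\
=\chi_\ep\bigl(a_1(t)-a_2(t)\bigr)\,
d\sigma_{a_1(t)-a_2}(y)\,d\sigma_{a_1-a_2(t)}(y)
\prod_{i=1}^2\frac{P(a_i(t),a_i)}{h_i(t)}.
\end{multline*}
The limit is $\chi_\ep(u_\ep)\,d\sigma_{u_\ep}(y)^2$. Since $\sigma(u_\ep)=0$,
this equals $d\vartheta_\ep(y)^2/\kappa^2$. Taking the $N$-th power gives (3).
\qed

\subsection{Cyclic cubic threefolds}
Let $X=\{f=0\}$ be a smooth cubic surface and
$F=f(x_1,\dots,x_4)-x_5^3$. Put $\la p,p'\ra=[p,p',e_5]$. For a Pl\"ucker
vector $p$ of a line $\ell\subset X$, change coordinates in $SL(4,\C)$ so that
$p=e_1\wedge e_2$, and put
\[
R(p)=\mathrm{Res}\bigl(\partial_3f|_\ell,\ \partial_4f|_\ell\bigr).
\]
This resultant is nonzero because $X$ is smooth. It is the invariant of a line
used in \cite{KW}.

The plane $p\wedge e_5$ cuts $Y$ in $3\ell$, so $3\alpha(\ell)=0$. We represent
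$3$-torsion points by $\ep\in\frac23\Z^{10}$. A change of $\ep$ by an element
of $2\Z^{10}$ multiplies $\vartheta_\ep$ by a cube root of unity. Hence
$\vartheta_\ep^3$ depends only on the point.

\begin{proposition}\label{prop:cyclic}
Let $\ell_1,\ell_2,\ell_3$ be distinct lines on $X$.
\begin{enumerate}
\item If they are mutually skew and $\bar u_\ep=\sum\alpha(\ell_i)$, then
\[
\vartheta_\ep(0)^3=\pm\kappa^3\,
\frac{\la p_1,p_2\ra\la p_1,p_3\ra\la p_2,p_3\ra}{R(p_1)R(p_2)R(p_3)}.
\]
The sign does not depend on $f$, the lines or the symplectic basis.
\item If $\bar u_\ep=\alpha(\ell_1)-\alpha(\ell_2)$, then
$d\vartheta_\ep(y)^3=\pm\kappa^3\Lambda(y)/(R(p_1)R(p_2))$, where
\[
\Lambda(y)=\begin{cases}
\la p_1,p_2\ra^2\,y_5^3&\text{if $\ell_1,\ell_2$ are skew},\\
[c,c_1,c_2,y,e_5]^2\,df_c(y)&\text{if }p_1=c\wedge c_1,\ p_2=c\wedge c_2.
\end{cases}
\]
In the last case $d\vartheta_\ep$ is an equation of the tritangent plane
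containing $\ell_1$ and $\ell_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first prove three facts about a line $\ell\subset X$.

(a) \emph{The divisor of $\la p,\cdot\,\ra$ on $S$ is $3C_\ell$.} Both divisors
have class $3C$ and are supported on the curve of lines meeting $\ell$. For
general $X$ this curve is irreducible \cite[\S2.2]{MT}, so they are equal. The
other cases follow by specialization.

(b) \emph{For any triangle, $\prod_j\la p,q_j\ra=-[\varpi,p]^3$.} Put
$x=\sum\la p,q_j\ra w_j$. Cramer's rule in $V/\ell$ gives
$x\equiv[\varpi,p]e_5$ modulo $\ell$. So both sides equal $F(x)$.

(c) \emph{We have $\lim\la p,p(t)\ra/h_p(t)^3=-R(p)^{-2}$.} By (a) and
Proposition \ref{prop:prime}, the limit does not depend on the arc. A pencil
of binary quadrics without base points is spanned by two squares. So we may
assume that $\partial_3f=\lambda x_1^2$ and $\partial_4f=x_2^2$ on $\ell$, and
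then $R(p)=\lambda^2$. By the implicit function theorem, the lines on $Y$ near
$\ell$ are parametrized by the linear form $x_5$ in $x_1,x_2$. Solving $F=0$,
we find the arc
\begin{gather*}
x_5=\lambda t(x_1+x_2),\\
x_3=\lambda^2t^3(x_1+3x_2)+O(t^6),\qquad
x_4=\lambda^3t^3(3x_1+x_2)+O(t^6).
\end{gather*}
Its velocity is $\varphi_w$ with $w=e_1+e_2$. Taking $y=e_4$, we get
$h_p(t)\sim2\lambda^3t^2$ and $\la p,p(t)\ra\sim-8\lambda^5t^6$. This proves
(c).

(1) By \eqref{eq:add}, $\bar u_\ep\notin\Theta$. Apply Theorem \ref{main}(2)
with $N=3$ and $\Phi=\prod\la p_i,\cdot\,\ra$. By (b) and (c), the result is the
square of the asserted formula. The quadruples $(f,\ell_1,\ell_2,\ell_3)$ form
a Zariski open subset of a vector bundle over the irreducible variety of
triples of skew lines. By Lemma \ref{lem:intrinsic}, the sign is a continuous
function on this connected set, hence constant.

(2) Apply Theorem \ref{main}(3) with
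$\Psi=\la p_1,\cdot\,\ra/\la p_2,\cdot\,\ra$. By (c) and symmetry, it suffices
to show that $[p_1(t),p_2,y]^3/\la p_1(t),p_2\ra$ tends to $\Lambda(y)$ for
skew lines and to $-\Lambda(y)$ otherwise. The first case is immediate. In the
second, put $\lambda(y)=[c,c_1,c_2,y,e_5]$, so that $df_c=k\lambda$ with
$k\ne0$. Take the arc on which $x_5$ is $t$ times a general linear form. Along
it, $c$ moves as $c+t\gamma e_5+t^3c'+O(t^6)$, where $\gamma\ne0$ and
$df_c(c')=\gamma^3$. Then $[p_1(t),p_2,y]=-t\gamma\lambda(y)+O(t^2)$ and
$\la p_1(t),p_2\ra\sim t^3\gamma^3/k$. The limit is
$-k\lambda(y)^3=-\Lambda(y)$.
\end{proof}

\subsection{Coble's polynomials}
We recall the setting of \cite[\S2.1, \S5.2]{MT}. A general marked cubic
surface is the blowing up of the points $P_i=(1,a_i^2,a_i)$ $(1\le i\le5)$ and
$P_6=(0,0,1)$, where the $a_i$ are now nonzero complex numbers. Write
$\prod(x-a_i)=x^5+s_1x^4+\dots+s_5$. The equation of the surface is
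\[
f=x_1x_3^2+f_1x_3-x_2x_4^2-f_2x_4-f_3,
\]
where
\begin{gather*}
f_1=s_4x_1^2+s_2x_1x_2-x_2^2,\qquad f_2=-s_5x_1^2+s_3x_1x_2+s_1x_2^2,\\
f_3=s_2x_2^3+s_4x_1x_2^2-s_1s_5x_1^2x_2-s_3s_5x_1^3.
\end{gather*}
At $(x_1,x_2)=(1,\xi)$ these forms satisfy
\begin{equation}\label{eq:normal}
f_2^2-\xi f_1^2-4\xi f_3=\prod_j(a_j^2-\xi).
\end{equation}
The surface contains the line $C_6=\{x_1=x_2=0\}$. For $b=a_i$ and $b=-a_i$ it
contains the lines $E_i$ and $L_{i6}$, with Pl\"ucker vectors
\[
p_b=\Bigl(1,\ b^2,\ \frac{f_2-bf_1}{2b},\ 0\Bigr)\wedge(0,0,b,1),
\]
where $f_1,f_2$ are evaluated at $(1,b^2)$. Put
$v_i=\alpha(E_i)-\alpha(L_{i6})$. The $80$ indices in \eqref{eq:MT} are the
points $v=\pm v_i\pm v_j\pm v_k$ with distinct $i,j,k$.

Let $D_{ijk}=\det(P_i,P_j,P_k)$. Let $D$ be the determinant of the values of
$X_1^2$, $X_2^2$, $X_3^2$, $X_1X_2$, $X_2X_3$, $X_3X_1$ at $P_1,\dots,P_6$. For
an even permutation $(i,j,k,l,m)$ of $(1,\dots,5)$, Coble's polynomials are
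\begin{gather*}
Z_{v_i+v_j+v_k}=D_{ijk}D_{lm6}D,\qquad Z_{-v}=-Z_v,\\
Z_{v_i+v_j-v_k}=D_{lij}D_{mij}D_{ik6}D_{jk6}D_{klm}D_{6lm}.
\end{gather*}

The theta constants of \cite[\S4.5]{MT} refer to a symplectic basis adapted to
the covering transformation $\rho$. They are
\[
\Theta_v=\theta_{\frac12(\one,\one)+\ep}(\tau,0),\qquad
\ep=\tfrac13(-\beta H,\beta),\qquad H=\mathrm{diag}(1,1,1,1,-1).
\]
Here $\bar u_\ep=v$, and $\beta\in\Z^5$ is an integral linear function of a lift
of $v$ to $\Z^5$, with $\beta H\cdot\beta\equiv0$ modulo $3$. The cube
$\Theta_v^3$ does not depend on the lift \cite[Lemma 4.11]{MT}.

\begin{corollary}\label{cor:MT}
Put $\Pi=\prod_{i<j}(a_i-a_j)^2(a_i+a_j)$. For all $80$ indices $v$,
\[
\Theta_v^3=\pm\frac{\kappa^3}{\Pi}\,Z_v,\qquad
\kappa^8=\det(\Omega/2\pi\ii)^4\,\Delta(f-x_5^3),
\]
with a sign independent of $v$.
\end{corollary}
\begin{proof}
The divisor of $\theta_{\frac12(\one,\one)}$ is symmetric, and it is stable
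under $\rho$ \cite[Proposition 4.8]{MT}. Its unique singular point is killed
by $2$ and by $1-\rho$, so it is $0$. Thus $\delta=\frac12(\one,\one)$. Choose
an even lift of $v$. Then $\beta\in2\Z^5$ and $\beta H\cdot\beta\in6\Z$, so
\eqref{eq:vartheta} gives $\Theta_v^3=\vartheta_\ep(0)^3$.

Since $E_i+L_{i6}+C_6$ is a plane section, we have
$\alpha(E_i)=\alpha(C_6)-v_i$ and $\alpha(L_{i6})=\alpha(C_6)+v_i$. For
$v=\pm v_i\pm v_j\pm v_k$, put $b_i=\pm a_i$, $b_j=\pm a_j$, $b_k=\pm a_k$ with
the same signs. The three lines $p_{b_i},p_{b_j},p_{b_k}$ are skew and their
sum is $-v$. Let $\zeta_v$ be the fraction in
Proposition \ref{prop:cyclic}(1) for these lines. As
$\vartheta_{-\ep}(0)=-\vartheta_\ep(0)$, it suffices to prove that
$Z_v=\Pi\zeta_v$. We claim that
\begin{equation}\label{eq:brackets}
\la p_b,p_{b'}\ra=(b'-b)(b'^2-b^2),\qquad
R(p_{\pm a_i})=\prod_{j\ne i}(a_j^2-a_i^2).
\end{equation}

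The first equality is the expansion of a determinant. For the second, let
$b=\pm a_i$. The two factors of $p_b$, together with $e_2,e_3$, form a basis of
determinant $1$. So $R(p_b)$ is the resultant of $\partial_2f$ and
$\partial_3f$ on the line. In the corresponding coordinates $(y_1,y_2)$ on the
line, $\partial_3f=y_1(f_2y_1/b+2by_2)$. Therefore
\[
R(p_b)=\partial_2f(0,0,b,1)\cdot4b^2\,\partial_2f(x^*),\qquad
x^*=\Bigl(1,\ b^2,\ -\frac{f_1}2,\ -\frac{f_2}{2b^2}\Bigr).
\]
The first factor is $-1$. The point $x^*$ is the critical point of
$f(1,\xi,x_3,x_4)$ as a function of $x_3,x_4$, for $\xi=b^2$. By
\eqref{eq:normal} the critical value is $\prod(a_j^2-\xi)/(4\xi)$, and
$\partial_2f(x^*)$ is its derivative at $\xi=b^2$. This proves
\eqref{eq:brackets}.

For indices at most $5$ we have $D_{ijk}=-(a_j-a_i)(a_k-a_i)(a_k-a_j)$ and
$D_{lm6}=a_m^2-a_l^2$. Also $D=\prod_{i<j}(a_j-a_i)$. Substitute these values
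in $Z_v$, and \eqref{eq:brackets} in $\zeta_v$. For an even permutation
$(i,j,k,l,m)$, both $Z_v$ and $\Pi\zeta_v$ become
\[
-(b_j-b_i)(b_k-b_i)(b_k-b_j)(a_m^2-a_l^2)\,D .\qedhere
\]
\end{proof}

Taking ratios gives \eqref{eq:MT} for general marked cubic surfaces, and hence
for all smooth ones by continuity.

\end{document}
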